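# A Fibonacci bound for the regularity of the homology of a complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen proved that $\operatorname{reg}L=\max_i\{\operatorname{reg}H_i(L)-i\}$ when the depths and dimensions of the homology of a graded complex $L$ satisfy certain inequalities. We prove a comparison for all complexes with finitely generated homology. If the inequalities fail by $\delta$, the two sides differ by less than $(4b)^{\phi_\delta}$, where $b$ measures the size of $L$ and $\phi_\delta$ is the $\delta$-th Fibonacci number. The exponent is optimal for $\delta\le4$. The proof also lowers the exponent in the classical regularity bound for ideals and modules in $n$ variables from order $2^n$ to $\phi_{n-1}$. Examples show that an exponent of order at least $3^{n/3}$ is necessary.

## 1. Introduction

Let $R$ be a standard graded algebra over a field $k$, and let $S=\operatorname{Sym}(R_1)=k[x_1,\dots,x_n]$, with graded maximal ideal $\mathfrak m$. Modules are graded and finitely generated unless stated otherwise. We put $\operatorname{depth}0=\infty$ and $\dim 0=\operatorname{reg}0=-\infty$.

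Let $L$ be a complex of graded $R$-modules with nonzero, finitely generated total homology, and write $H_i=H_i(L)$. Its regularity is
$$\operatorname{reg}L=\max\{a+j: H^a_{\mathfrak m}(L)_j\ne0\}=\max\{j-i:\operatorname{Tor}^S_i(k,L)_j\neq0\};$$
see [Ng, §2]. We study the *excess*
$$\varepsilon(L)=\max_i\{\operatorname{reg}H_i-i\}-\operatorname{reg}L.$$

### Previous results

The main theorem of Nguyen [Ng, Theorem 6.2] states that $\varepsilon(L)=0$ if $\operatorname{depth}H_i\ge\dim H_{i+1}-1$ for all $i<\sup L$. It unifies bounds for Tor and Ext due to Caviglia, Eisenbud–Huneke–Ulrich, Chardin, and Chardin–Divaani-Aazar.

Without such a hypothesis, the best general results I know are the following.

* **Complexes.** Chardin, Ha and Hoa [CHH, §2] bound the regularity of the homology of any free complex, with exponent $2^{n-2}$. For a linear complex of free $S$-modules of ranks at most $b$, they obtain $\varepsilon(L)\le b^{2^{n-2}}+1$.
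* **Ideals and modules.** If $I\subset S$ is generated in degrees at most $d$, then $\operatorname{reg}I\le(2d)^{2^{n-2}}$ by Galligo, Giusti and Caviglia–Sbarra [CS]. Chardin, Fall and Nagel [CFN] extended such bounds to modules and proved $\operatorname{reg}I\le(3d^2(d-1))^{2^{n-4}}+1$ for $n\ge4$. See [CD] for refinements.
* **First syzygies.** For the degrees of generators of the first syzygy module, Lazard [La] lowered the exponential growth rate of Hermann's exponent [He] from $2$ to $\sqrt3$.
* **Lower bounds.** Refining Mayr–Meyer [MM], Yap [Ya] constructed examples whose exponent has growth rate $\sqrt2$.

### New results

Define the *gap* $\delta(L)$ as the least integer $\delta\ge0$ such that
$$\dim H_j\le\operatorname{depth}H_i+(j-i)+\delta\qquad\text{for all }i<j.$$
Clearly $\delta(L)\le\max\{\dim R-1,0\}$.

Let $F$ be the minimal $S$-free resolution of $L$. Put $r=\operatorname{reg}L$ and $C_i=\operatorname{coker}(F_{i+1}\to F_i)$. Define the *size*
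$$b(L)=\max_i\dim_k(C_i)_{r+i}.$$
Then $1\le b(L)\le\max_i\dim_k(F_i)_{r+i}$. If $F$ is linear, $b(L)$ is the largest rank of an $F_i$.

Let $\phi_1=\phi_2=1$ and $\phi_{j+2}=\phi_{j+1}+\phi_j$.

**Theorem A.** *If $\delta(L)=0$, then $\varepsilon(L)=0$. If $\delta=\delta(L)\ge1$, then*
$$\operatorname{reg}L\ \le\ \max_i\{\operatorname{reg}H_i(L)-i\}\ <\ \operatorname{reg}L+\big(4\,b(L)\big)^{\phi_\delta}.$$

The case $\delta=0$ is Nguyen's theorem (see Remark 3.3). The upper bound for $\delta\ge1$ is new, and it improves [CHH] in two ways. Its exponent depends only on the gap, not on the number of variables or the dimension. Moreover, even for the largest possible gap $\delta=n-1$, the exponent is $\phi_{n-1}$ instead of $2^{n-2}$.

The second improvement comes from the following theorem.

**Theorem B.** *Let $n\ge2$ and $b,d\ge1$. Suppose that an $S$-module $M$ has a presentation with at most $b$ generators, of degrees in $[0,d]$, and with relations of degrees at most $d$. Then*
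$$\operatorname{reg}M\le(4bd)^{\phi_{n-1}}-2.$$
*In particular, $\operatorname{reg}I<(4d)^{\phi_{n-1}}$ for every homogeneous ideal generated in degrees at most $d$.*

Thus $\operatorname{reg}I$ is $O(d^2)$, $O(d^3)$, $O(d^5)$ in four, five and six variables, where [CFN] gives $O(d^3)$, $O(d^6)$, $O(d^{12})$.

Let $p(m)$ be the largest product of positive integers with sum $m$, and put $p(0)=1$. Note that $p(m)\ge3^{\lfloor m/3\rfloor}$.

**Theorem C.** *For each $n\ge2$ there is a constant $c_n$ with the following property. Over any field and for every $N\ge1$, there is a matrix of linear forms in $n$ variables, with at most $c_nN$ rows and columns, whose cokernel has regularity at least $N^{p(n-2)}-2$.*

Such a matrix is a two-term complex $L$ with $\operatorname{reg}L=0$, $\delta(L)\le n-1$ and $b(L)\le c_nN$. So the best exponent of $b(L)$ valid for all complexes of gap at most $\delta$ lies between $p(\delta-1)$ and $\phi_\delta$:

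| $\delta$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| lower bound $p(\delta-1)$ | 1 | 1 | 2 | 3 | 4 | 6 | 9 |
| Theorem A | 1 | 1 | 2 | 3 | 5 | 8 | 13 |
| [CHH], when $n=\delta+1$ | 1 | 2 | 4 | 8 | 16 | 32 | 64 |

The exponent in Theorem A is therefore optimal for $\delta\le4$. I do not determine the optimal exponent for $\delta\ge5$. Its growth rate lies between $3^{1/3}$ and the golden ratio, and both ends improve the earlier rates:
$$\sqrt2<3^{1/3}<\tfrac{1+\sqrt5}{2}<\sqrt3.$$

All the invariants above are unchanged by field extension, so in Sections 2 and 3 we assume that $k$ is infinite.

## 2. Proof of Theorem B

Let $A:F\to G$ be a degree-preserving map of graded free $S$-modules with fixed homogeneous bases, and let $E=\ker A$. For positive integers $b,d,D$, we say that $A$ has *type $(b,d,D)$* if:

1. $G$ has rank at most $b$ and is generated in nonnegative degrees, and the entries of $A$ have degree at most $d$;
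2. $F$ is generated in degrees at most $D$;
3. $E_{\le D}$ spans the vector space $E\otimes_S\operatorname{Frac}S$.

We eliminate one variable at a time, as in Hermann's method. The new point is to carry condition (3) through the induction. We verify it for each new matrix using the minors of the *previous* matrix, which have much smaller degree.

**Lemma 2.1.** *Assume (1). There are nonzero forms $f_1,\dots,f_q$ of degree at most $bd$, with greatest common divisor $1$, and $S$-linear maps $\pi_j:F\to E$, homogeneous of degree $\deg f_j$, such that $\pi_j(v)=f_jv$ for all $v\in E$.*

*Proof.* If $A=0$, take $f_1=1$ and $\pi_1=\mathrm{id}$. Otherwise, delete rows without changing the kernel until $A$ has exactly $\rho=\operatorname{rank}A\le b$ rows.

For each set $J$ of $\rho$ columns with $\Delta_J=\det A_J\ne0$, consider
$$\Delta_J\,\mathrm{id}_F-\iota_J\operatorname{adj}(A_J)A,$$
where $\iota_J$ is the inclusion of the summand of $F$ indexed by $J$. This map is homogeneous of degree $\deg\Delta_J\le bd$. It takes values in $E$ and acts on $E$ as multiplication by $\Delta_J$.

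By Cramer's rule, each entry of $\operatorname{adj}(A_J)A$ is zero or, up to sign, a maximal minor of $A$. So we may divide all these maps, and all the $\Delta_J$, by the greatest common divisor of the maximal minors. ∎

**Proposition 2.2.** *Let $n\ge3$ and let $A$ have type $(b,d,D)$. There is a map $A'$ of type $(bD,\ d,\ D+2bd-2)$ over a polynomial ring in $n-1$ variables such that*
$$\operatorname{reg}\ker A\le\max\{D,\operatorname{reg}\ker A'\}.$$

*Proof.* **Step 1: construction.** By (3), there are $v_1,\dots,v_s\in E_D$ that form a basis of $E\otimes\operatorname{Frac}S$. Choose a nonzero point $\mathbf a\in k^n$ at which $A$ has its generic rank and the vectors $v_i(\mathbf a)$ are independent. These vectors then form a basis of $\ker A(\mathbf a)$.

Change coordinates so that $\mathbf a=(1,0,\dots,0)$. Write $x=x_1$ and $S'=k[x_2,\dots,x_n]$.

Let $F^j=S'\cdot F_{\le j}$. This is a graded free $S'$-module. It has a basis consisting of the elements $x^ie$, where $e$ is a basis element of $F$ and $i+\deg e\le j$. Define $G^j$ in the same way. Then $A(F^j)\subseteq G^j$. Let
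$$A':F^{D-1}\to G^{D-1}$$
be the restriction of $A$, and let $E'=\ker A'=E\cap F^{D-1}$.

The module $G^{D-1}$ has rank at most $bD$. The entries of $A'$ are coefficients of powers of $x$ in entries of $A$, so they have degree at most $d$. Thus $A'$ satisfies (1) and (2) for the asserted type.

**Step 2: comparison of kernels.** Let $V=\bigoplus_iSv_i\cong S(-D)^s$. We claim that
$$E=E'\oplus V\quad\text{as graded }S'\text{-modules}.\tag{2.1}$$

For $j\ge D$, the quotient $F^j/F^{j-1}$ has the $S'$-basis $x^{j-\deg e}e$, where $e$ runs through all basis elements of $F$. The induced map $F^j/F^{j-1}\to G^j/G^{j-1}$ has matrix $A(\mathbf a)$, possibly with some zero rows omitted. The class of $x^{j-D}v_i$ is $v_i(\mathbf a)$. Hence these classes form an $S'$-basis of the kernel of the induced map.

Consequently, for $j\ge D$, every element of $E\cap F^j$ is congruent modulo $V$ to an element of $E\cap F^{j-1}$. This gives $E=E'+V$.

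Now let $\sum g_iv_i\ne0$, and let $m$ be the largest $x$-degree of a $g_i$. This element has nonzero class in $F^{D+m}/F^{D+m-1}$, so it is not in $E'$. This proves (2.1).

The $S$-module $E/V$ is isomorphic to $E'$ over $S'$. In particular it is finite over $S'$, so it has the same regularity over $S$ and over $S'$. Therefore $\operatorname{reg}E\le\max\{D,\operatorname{reg}E'\}$.

**Step 3: condition (3) for $A'$.** Put $h=bd$ and $K=\operatorname{Frac}S'$. Take $f_j$ and $\pi_j$ from Lemma 2.1, applied to $A$. By Gauss's lemma the $f_j$ have no common factor in $K[x]$, so
$$\sum_j\alpha_jf_j=1\quad\text{for some }\alpha_j\in K[x].$$
Dividing by $f_1$ with remainder, we may assume $\deg_x\alpha_j<\deg_xf_1\le h$ for $j\ge2$. The equation then gives $\deg_x\alpha_1\le h-1$ as well.

Let $v\in E'\subseteq F^{D-1}$. Each $\alpha_jv$ lies in $K\otimes_{S'}F^{D+h-2}$, which is the $K$-span of $F_{\le D+h-2}$. Extend the $\pi_j$ to $K[x]$-linear maps. Then
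$$v=\sum_j\pi_j(\alpha_jv).$$
Since $\pi_j$ raises degrees by at most $h$, the element $v$ lies in the $K$-span of $E_{\le D+2h-2}$.

The projection $E\to E'$ given by (2.1) is $S'$-linear, preserves degrees and fixes $v$. Applying it shows that $v$ lies in the $K$-span of $E'_{\le D+2h-2}$, as required. ∎

*Proof of Theorem B.* Let $A:F\to G$ be the given presentation, and let $E=\ker A$. By Lemma 2.1 we have $f_1E\subseteq\pi_1(F)\subseteq E$, and $\pi_1(F)$ is generated in degrees at most $d+bd$. So $A$ has type $(b,d,2bd)$. Define
$$h_0=bd,\qquad D_0=2bd,\qquad h_{c+1}=h_cD_c,\qquad D_{c+1}=D_c+2h_c-2.$$
The sequence $D_c$ is nondecreasing, and $D_c\ge2$.

After $c$ applications of Proposition 2.2, we have a map of type $(h_c/d,d,D_c)$ in $n-c$ variables. For $c=n-2$, its kernel is a second syzygy in two variables, hence free. By (3), all basis elements of this kernel have degree at most $D_{n-2}$. Therefore $\operatorname{reg}E\le D_{n-2}$.

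We have $D_c\le2h_c$ for all $c$. Indeed, this holds for $c=0$, and it implies $D_{c+1}\le4h_c\le2h_{c+1}$. It follows that
$$4h_{c+2}=4h_{c+1}D_{c+1}\le(4h_{c+1})(4h_c).$$
Put $X=4bd$. Since $4h_0=X$ and $4h_1\le X^2$, we get $4h_c\le X^{\phi_{c+2}}$. Hence $D_c\le X^{\phi_{c+1}}$ for all $c\ge0$, and so
$$\operatorname{reg}E\le(4bd)^{\phi_{n-1}}.\tag{2.2}$$
Finally, $\operatorname{reg}M\le\max\{d,\operatorname{reg}E-2\}\le(4bd)^{\phi_{n-1}}-2$. ∎

Homogenizing and applying (2.2) in $n+1$ variables improves the Hermann–Lazard bound.

**Corollary 2.3.** *Consider a matrix with $b$ rows whose entries are polynomials of degree at most $d$ in $n\ge1$ variables, not necessarily homogeneous, where $b,d\ge1$. Its kernel is generated by vectors of degree at most $(4bd)^{\phi_n}$.*

## 3. Proof of Theorem A

### The lower bound and the case of gap zero

These statements are due to Nguyen; we include a short proof. Consider the spectral sequence of graded modules
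$$E_2^{a,-i}=H^a_{\mathfrak m}(H_i)\ \Longrightarrow\ H^{a-i}_{\mathfrak m}(L).$$
It gives
$$\operatorname{reg}L\le\max_i\{\operatorname{reg}H_i-i\},\tag{3.1}$$
with equality if it degenerates at $E_2$.

For $s\ge2$, the differential $d_s$ maps a subquotient of $H^a_{\mathfrak m}(H_i)$ to a subquotient of $H^{a+s}_{\mathfrak m}(H_{i+s-1})$. Suppose that $\delta(L)=0$ and that the source is nonzero. Then
$$\dim H_{i+s-1}\le\operatorname{depth}H_i+s-1<a+s,$$
so the target is zero. Hence $\varepsilon(L)=0$.

### Reduction to $\delta+1$ variables

Call a bounded complex $P=(\cdots\to P_1\to P_0\to0)$ of finitely generated graded free $S$-modules *normalized* if each $P_j$ is generated in degrees at most $j$. We use the following known lemma, which goes back to Gruson, Lazarsfeld and Peskine.

**Lemma 3.1** ([CFN, Lemma 2.2]). *If $P$ is normalized and $\dim H_j(P)\le j$ for all $j\ge1$, then $\operatorname{reg}H_0(P)\le0$.*

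The next proposition extends it to homology of arbitrary dimension.

**Proposition 3.2.** *Let $P$ be normalized, let $M=H_0(P)$, and let $b,\delta\ge1$. Suppose that $\dim_kM_0\le b$ and*
$$\dim H_j(P)\le\operatorname{depth}M+j+\delta\qquad\text{for all }j\ge1.$$
*Then $\operatorname{reg}M\le\beta:=(4b)^{\phi_\delta}-2$.*

*Proof.* We may assume $M\ne0$. Multiplication by a general linear form $y$ has a kernel of finite length on each $H_j(P)$. The exact sequences
$$0\to H_j(P)/yH_j(P)\to H_j(P/yP)\to(0:_{H_{j-1}(P)}y)(-1)\to0$$
therefore give
$$\dim H_j(P/yP)\le\max\{\dim H_j(P)-1,\,0\}.\tag{3.2}$$

**Step 1: reduction to depth zero.** If $\operatorname{depth}M>0$, replace $P$ by $P/yP$ over $S/(y)$. This preserves $\operatorname{reg}M$, lowers $\operatorname{depth}M$ by one and does not increase $\dim_kM_0$. By (3.2) the hypothesis persists. So we may assume $\operatorname{depth}M=0$, and hence $\dim H_j(P)\le j+\delta$ for $j\ge1$.

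If $n\le1$, Lemma 3.1 finishes the proof. Otherwise we may replace $\delta$ by $\min\{\delta,n-1\}$, and so assume $\delta+1\le n$.

**Step 2: Koszul homology in low degrees.** Choose successively general linear forms $\mathbf y=y_1,\dots,y_{\delta+1}$, and put $\bar P=P/\mathbf yP$. By (3.2),
$$\dim H_j(\bar P)\le j-1\qquad(j\ge1).$$
Apply Lemma 3.1 to $\bar P$, and also to the complex with terms $\bar P_{j+1}(1)$ for $j\ge0$. This gives
$$\operatorname{reg}M/\mathbf yM\le0,\qquad\operatorname{reg}\operatorname{coker}(\bar P_2\to\bar P_1)\le1.\tag{3.3}$$
The module $H_1(\bar P)$ is a submodule of finite length of this cokernel, so it vanishes in degrees at least $2$.

Let $T=k[\mathbf y]\subseteq S$. The complex $P$ consists of free $T$-modules, and $P_1\to P_0$ presents $M$. Hence $H_1(\bar P)$ surjects onto $\operatorname{Tor}_1^T(M,k)$, and
$$\operatorname{Tor}^T_1(M,k)_{\ge2}=0.\tag{3.4}$$

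**Step 3: splitting over $T$.** The module $M$ need not be finite over $T$. However, it is bounded below with finite-dimensional graded pieces, so it has a minimal graded free $T$-presentation.

By (3.4), all relations have degree at most $1$. By minimality, they involve only the finitely many generators of degree at most $0$. Therefore
$$M=U\oplus W$$
over $T$, where $W$ is free, and $U$ is finitely generated with generators in degrees at most $0$ and relations in degrees at most $1$.

We now truncate, as in [CHH] and [CD]. The module $\operatorname{Tor}^T_{j+1}(U/U_{\ge0},k)$ lives in degrees at most $j$. By the long exact sequence, $U_{\ge0}$ is generated in degree $0$ and has linear relations. It has at most $b$ generators. Theorem B, applied in $\delta+1$ variables, gives $\operatorname{reg}U_{\ge0}\le\beta$. Hence $\operatorname{reg}U\le\beta$.

**Step 4: return to $S$.** For $j\ge1$, the Koszul homology $H_j(\mathbf y;M)=\operatorname{Tor}_j^T(U,k)$ has finite length and lives in degrees at most $\beta+j$. The case $j=0$ is controlled by (3.3).

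Tensoring with a Koszul complex on linear forms does not change regularity, as one sees from the description by $\operatorname{Tor}^S(k,-)$. So (3.1) yields
$$\operatorname{reg}M=\operatorname{reg}K(\mathbf y;M)\le\max_j\{\operatorname{reg}H_j(\mathbf y;M)-j\}\le\beta.\qquad∎$$

### The upper bound

Let $\delta=\delta(L)\ge1$, $b=b(L)$ and $\beta=(4b)^{\phi_\delta}-2$. Let $F$, $r$ and $C_i$ be as in the introduction. There are exact sequences
$$0\to H_i\to C_i\to F_{i-1}\to C_{i-1}\to0.\tag{3.5}$$
The depth lemma gives $\operatorname{depth}C_i\ge\min\{\operatorname{depth}H_i,\ n,\ \operatorname{depth}C_{i-1}+1\}$. Since $C_i=0$ for $i\ll0$, induction gives
$$\operatorname{depth}C_i\ge\min\Big\{n,\ \min_{l\le i}(\operatorname{depth}H_l+i-l)\Big\}.$$
By the definition of the gap, and because all dimensions are at most $n$, it follows that
$$\dim H_{i+j}\le\operatorname{depth}C_i+j+\delta\qquad(j\ge1).$$

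Thus Proposition 3.2 applies to the normalized complex with terms $P_j=F_{i+j}(r+i)$ for $j\ge0$. It gives $\operatorname{reg}C_i\le r+i+\beta$ for every $i$. By (3.5),
$$\operatorname{reg}H_i\le\max\{\operatorname{reg}C_i,\ \operatorname{reg}F_{i-1}+1,\ \operatorname{reg}C_{i-1}+2\}\le r+i+\beta+1.$$
This proves Theorem A. ∎

**Remark 3.3.** If the nonzero homology occupies consecutive degrees, Nguyen's hypothesis is equivalent to $\delta(L)=0$, because depth is at most dimension. In general, with our conventions for the zero module, the condition must be imposed on all pairs $i<j$. For example, the truncated Koszul complex $S(-2)^3\to S(-1)^3\to S$ in three variables has $H_0=k$, $H_1=0$ and $H_2=S(-3)$. It has $\varepsilon=\delta=1$.

### Consequences

Let $M,N$ be nonzero $R$-modules with $\operatorname{pd}_RM<\infty$. By [Ng, §§3, 5],
$$\operatorname{reg}(M\otimes_R^{\mathbf L}N)=\operatorname{reg}M+\operatorname{reg}N-\operatorname{reg}R,\qquad \operatorname{reg}\mathbf R\mathrm{Hom}_R(M,N)=\operatorname{reg}N-\operatorname{indeg}M.$$
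So Theorem A bounds the regularity of all $\operatorname{Tor}^R_i(M,N)$ and $\operatorname{Ext}_R^i(M,N)$, with no restriction on their depths or dimensions.

For the zeroth homology, the size is a single value of a Hilbert function. Applying Proposition 3.2 to twists of the minimal $S$-free resolutions of $M\otimes^{\mathbf L}_RN$ and $K(x;M)$ gives the following.

**Corollary 3.4.** *Let $M,N$ be nonzero $R$-modules and let $b,\delta\ge1$.*

1. *Suppose $\operatorname{pd}_RM<\infty$, and put $r=\operatorname{reg}M+\operatorname{reg}N-\operatorname{reg}R$. If $\dim_k(M\otimes_RN)_r\le b$ and $\dim\operatorname{Tor}^R_j(M,N)\le\operatorname{depth}(M\otimes_RN)+j+\delta$ for all $j\ge1$, then*
$$\operatorname{reg}(M\otimes_RN)\le r+(4b)^{\phi_\delta}-2.$$
2. *Let $x$ be any linear form, and put $r=\operatorname{reg}M$. If $\dim_k(M/xM)_r\le b$ and $\dim(0:_Mx)\le\operatorname{depth}M/xM+1+\delta$, then*
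$$\operatorname{reg}M/xM\le r+(4b)^{\phi_\delta}-2.$$

## 4. Proof of Theorem C

As in [MM] and [Ya], we encode a large power by a small presentation and then use that presentation as a subroutine. We show that $m$ new variables suffice to raise the encoded exponent to its $m$-th power. The best rate comes from $m=3$. The binomials below are modelled on Caviglia's four-variable example [Ca] and on the monomial curve examples of Chardin and Fall [CF].

Until the final homogenization, modules in this section are ungraded.

**Definition.** Let $Y$ be a finite set of variables and $z$ a further variable. An *$e$-gadget over $Y$ of size $s$* is a $k[Y,z]$-module with a presentation having at most $s$ generators and at most $s$ relations, all coefficients being of degree at most $1$. Two of the generators, $g$ and $g'$, are required to satisfy
$$g'=z^eg,\qquad\operatorname{Ann}(g)\subseteq(Y).$$

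For example, generators $g_0,\dots,g_N$ with relations $g_{i+1}=zg_i$ give an $N$-gadget over $\varnothing$ of size $N+1$.

**Lemma 4.1.** *For each $m\ge1$ there is a constant $\kappa_m$ such that an $e$-gadget $\Gamma$ over $Y$ of size $s$ yields an $e^m$-gadget over $Y\sqcup\{y_1,\dots,y_m\}$ of size $\kappa_ms$.*

*Proof.* For $m=1$, extend scalars. Let $m\ge2$ and write $\mathbf y=y_1,\dots,y_m$.

**Step 1: a model using $e$-th powers.** Let $Q$ be the quotient of $k[\mathbf y,z]$ by the binomials
$$y_2-z^ey_1,\qquad y_{i+1}y_1^e-y_1y_i^e\quad(2\le i<m).$$
We claim that in $Q$
$$y_1^{(i-2)e}\big(y_i-z^{e^{i-1}}y_1\big)=0\qquad(2\le i\le m).\tag{4.1}$$
This holds for $i=2$. Since $u-v$ divides $u^e-v^e$, equation (4.1) for a given $i$ implies
$$y_1^{(i-2)e}\big(y_i^e-z^{e^i}y_1^e\big)=0.\tag{4.2}$$
If $i<m$, multiply (4.2) by $y_1$ and use $y_1y_i^e=y_{i+1}y_1^e$. This gives (4.1) for $i+1$.

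Put $\gamma=y_1^{(m-1)e}$ and $\gamma'=y_1^{(m-2)e}y_m^e$. Then (4.2) for $i=m$ says that $\gamma'=z^{e^m}\gamma$.

There is a $k[z]$-algebra map $Q\to k[z,t]$ with $y_1\mapsto t$ and $y_i\mapsto z^{e^{i-1}}t$ for $i\ge2$. It does not kill $\gamma$, so every polynomial annihilating $\gamma$ maps to zero. Setting $t=0$ shows that
$$\operatorname{Ann}_{k[\mathbf y,z]}(\gamma)\subseteq(\mathbf y).\tag{4.3}$$

**Step 2: a presentation of $Q$.** The binomials and the elements $\gamma,\gamma'$ involve at most $2m$ monomials. Each is a product of at most $m$ factors of the form $\xi$ or $\xi^e$, where $\xi$ is one of the variables $\mathbf y,z$.

Introduce a generator for $1$ and one for each partial product of each of these monomials. This presents $Q$ as a $k[\mathbf y,z]$-module, with $\gamma$ and $\gamma'$ among the generators. The numbers of generators and relations are bounded in terms of $m$. Each relation has one of the forms
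$$v'=v,\qquad v'=\xi v,\qquad v'=\xi^ev,$$
where $v$ and $v'$ are generators.

**Step 3: substitution.** Work over $\Lambda=k[Y,\mathbf y,z]$. For each relation of the third form, take a copy of $\Gamma\otimes_{k[Y,z]}\Lambda$, formed along the map that fixes $Y$ and sends $z$ to $\xi$. Replace the relation by the presentation of this copy, together with the relations $g=v$ and $g'=v'$. All the copies use the same variables $Y$.

Call the resulting module $\tilde\Gamma$, and let $\tilde\gamma,\tilde\gamma'$ be its generators corresponding to $\gamma,\gamma'$. Its presentation has coefficients of degree at most $1$, and size $\kappa_ms$ for a constant $\kappa_m$ depending only on $m$. All defining relations of $Q$ hold in $\tilde\Gamma$. Hence $\tilde\gamma'=z^{e^m}\tilde\gamma$.

It remains to control the annihilator of $\tilde\gamma$. Regard $Q$ as a $\Lambda$-module killed by $Y$, and embed it in an injective $\Lambda$-module $\mathcal I$.

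In each copy of $\Gamma\otimes\Lambda$, flatness gives $\operatorname{Ann}_\Lambda(g)\subseteq(Y)$. So $g\mapsto v$ defines a map $\Lambda g\to Q\subseteq\mathcal I$, which extends to the whole copy. The extension sends $g'=\xi^eg$ to $\xi^ev=v'$.

These maps therefore combine to a map $\tilde\Gamma\to\mathcal I$ that sends $\tilde\gamma$ to $\gamma$. By (4.3), $\operatorname{Ann}_\Lambda(\tilde\gamma)\subseteq(Y,\mathbf y)$. ∎

*Proof of Theorem C.* Write $n-2=m_1+\dots+m_l$ with $\prod m_i=p(n-2)$. Start from the $N$-gadget over $\varnothing$ and apply Lemma 4.1 successively. We obtain an $e$-gadget $\Gamma$ of size $c_nN$ over a set $Y$ of $n-2$ variables, where $e=N^{p(n-2)}$.

Using a new variable $w$, homogenize every entry of its presentation matrix to a linear form in $S=k[Y,z,w]$. Let $M$ be the cokernel, so that $M/(w-1)M=\Gamma$. Let $M'=M/(Sg+Sg')$, which is presented by the same matrix with two rows deleted. Define $Z$ by the exact sequence
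$$0\to Z\to S^2\xrightarrow{(g,\,g')}M\to M'\to0.$$

The homogeneous element $w^eg'-z^eg$ vanishes modulo $w-1$, so it is killed by a power of $w$. Thus $w^j(-z^e,w^e)\in Z$ for some $j$. In particular, $Z\not\subseteq(Y)S^2$.

On the other hand, let $(f,f')\in Z$ be homogeneous of degree less than $e$. Setting $w=1$ and using the two gadget properties gives
$$f(0,z,1)+z^ef'(0,z,1)=0.$$
For degree reasons both terms vanish. Since $f$ and $f'$ are homogeneous, they lie in $(Y)$.

So $Z$ has a minimal generator of degree at least $e$. Hence
$$e\le\operatorname{reg}Z\le\max\{0,\ \operatorname{reg}M+1,\ \operatorname{reg}M'+2\},$$
and one of $M$, $M'$ has regularity at least $e-2$. ∎

The same growth rate occurs for ideals.

**Corollary 4.2.** *For each $n\ge4$ there is $c>0$ such that, for all large $d$, some ideal $I$ generated by forms of degree $d$ in $n$ variables has $\operatorname{reg}I\ge c\,d^{\,p(n-4)}$.*

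*Proof.* Apply Theorem C over a polynomial ring $T$ in $n-2$ variables, with $N=\lfloor d/c_{n-2}\rfloor$. Let $(a_{ij})$ be the resulting matrix and $M$ its cokernel. The matrix has at most $d$ rows. In $T[s,t]$, let $I$ be generated by $(s,t)^d$ and the forms $\sum_ia_{ij}s^{i-1}t^{d-i}$, one for each column $j$.

Then $T[s,t]/I$ is finite over $T$ and has $M(1-d)$ as a direct summand over $T$. Hence $\operatorname{reg}I\ge\operatorname{reg}M\ge N^{p(n-4)}-2$. ∎
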